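\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{define}{Definition}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rmq}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}

\title{A necessary and sufficient condition for the well-posedness of Schr\"odinger boundary value problems,
and Strichartz estimates}
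\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which boundary value problems for the Schr\"odinger equation are well-posed, for boundary data of
optimal Sobolev regularity, on a smooth bounded or exterior domain without tangencies of infinite order. The
boundary operator is any causal, time independent, classical pseudodifferential operator. Well-posedness holds
if and only if the uniform Kreiss-Lopatinskii condition is satisfied and the product of the reflection
coefficients decays exponentially along trapped billiard trajectories. In particular the analogue of Kreiss'
theorem is true exactly on non trapping domains. On each bounded domain, some problems that satisfy the
Kreiss-Lopatinskii condition are ill-posed even for $C^\infty$ data. We also show that every well-posed
problem has scale invariant Strichartz estimates, with the full non endpoint range outside strictly convex
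obstacles, and we apply them to nonlinear equations up to the $L^2$ critical power.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $\Omega\subset\R^d$, $d\geq2$, be a connected open set with smooth compact boundary $\Gamma$ and outward
normal $\nu$. Thus $\Omega$ is either bounded or the exterior of an obstacle. We study the initial boundary
value problem
\begin{equation}\label{IBVP}
\left\{
\begin{array}{ll}
i\partial_tu+\Delta u=f&\text{in }(0,T)\times\Omega,\\
u|_{t=0}=u_0,\\
Bu=g&\text{on }(0,T)\times\Gamma.
\end{array}
\right.
\end{equation}
When $u_0=0$ and $f=0$ we speak of the pure boundary value problem (pure BVP). Throughout the paper we assume
that \emph{no straight line has a contact of infinite order with $\Gamma$}. This is the usual condition under
which the billiard flow is well defined. It holds for instance if $\Gamma$ is analytic.

The operator $B$ is defined through the Laplace transform $\mL g(\tau)=\int_0^\infty e^{-\tau t}g(t)dt$. We
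parametrize $\{\re\tau>0\}$ by
\[
z^2=i\tau,\qquad z\in Q:=\{\re z>0,\ \im z>0\},
\]
and we require
\[
\mL(Bu)=B_1(z)\mL(u|_\Gamma)+B_2(z)\mL(\partial_\nu u).
\]
Here $B_1,B_2$ are holomorphic in $\{z\in Q,\ |z|>1\}$, and are classical pseudodifferential operators on
$\Gamma$ with parameter $z$ \cite{Shubin}, of orders $0$ and $-1$. Their principal symbols $b_j(x,\xi',z)$ are
homogeneous in $(\xi',z)$ and smooth on $T^*\Gamma\times\overline Q$ away from $(\xi',z)=0$. The Dirichlet
condition is $B_1=1$, $B_2=0$. Conditions of order one, such as oblique derivative conditions or the absorbing
condition $\partial_\nu u+e^{-i\pi/4}\partial_t^{1/2}u=0$ used in numerical analysis \cite{AABES}, enter this
class after composition with $(\partial_t-\Delta_\Gamma)^{-1/2}$.

In \cite{Au19}, Audiard points out two basic problems about \eqref{IBVP}:
\begin{enumerate}
\item find the condition on $B$ that makes the problem well-posed;
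\item find the regularity of $g$ that is needed to obtain $u\in C_tH^s$.
\end{enumerate}
Both have been studied mostly for flat boundaries. On the half line the right space for Dirichlet data is
$H_t^{s/2+1/4}$ \cite{Holmer,BSZ}. On a half space, the algebraic condition that Kreiss \cite{Kreiss} and
Sakamoto \cite{Sakamoto} found for hyperbolic problems was adapted in \cite{Au12}. It gives solutions in
$C_tH^s$ for data in
\[
\bH^{s+1/2}=H_t^{s/2+1/4}L^2\cap L^2_tH^{s+1/2}.
\]
Strichartz estimates on the half space, with data in a slightly larger space $\mathcal H^s$ of the same
scaling, were proved locally in time in \cite{RSZ} and globally in \cite{Au19}. For endpoint estimates and
nonlinear developments see the recent works \cite{FLL,GS}.

For curved boundaries the homogeneous Dirichlet problem has a rich theory. Local smoothing holds outside non
trapping obstacles \cite{BGT} and fails in the presence of trapped rays \cite{Doi,Burq04}. Strichartz estimates
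without loss hold outside a strictly convex obstacle \cite{Iva}, and in a restricted range outside any non
trapping obstacle \cite{BSS}. For nonzero Dirichlet data, \cite{Au15} gives well-posedness in $\bH^{s+1/2}$
under geometric assumptions on the obstacle, and Strichartz estimates with loss. We know of no criterion for
general $B$ on curved domains.

We give such a criterion, and it is not algebraic. A wave packet of frequency $\lambda$ travels a distance
$2\lambda t$ in time $t$. If it is trapped, it is reflected an unbounded number of times as
$\lambda\to\infty$, however small $t$ is. The long time behaviour of the billiard flow therefore matters
already for local in time well-posedness.

\paragraph{Statement of the main results}
For $z\in Q$ let $\kappa=\sqrt{|\xi'|^2-z^2}$ be the root with $\re\kappa>0$. It has $\im\kappa<0$ and extends
continuously to $z\in\overline Q$. The \emph{uniform Kreiss-Lopatinskii condition} is
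\begin{equation}\label{UKL}\tag{KL}
\mD:=b_1+\kappa b_2\neq0\quad\text{for all }(x,\xi',z)\in T^*\Gamma\times\overline Q,\ (\xi',z)\neq0.
\end{equation}
For $x\in\Gamma$ and a unit vector $\xi$ with tangential part $\xi'$, we set
\[
w(x,\xi)=b_1(x,\xi',1)+i(\xi\cdot\nu)b_2(x,\xi',1).
\]
This is the factor by which $B$ multiplies a high frequency wave of direction $\xi$. If $\xi\cdot\nu\leq0$,
then $w=\mD(x,\xi',1)$. Under \eqref{UKL} we can therefore define the reflection coefficient
\[
R(x,\xi)=-\frac{w(x,\xi)}{w(x,\xi-2\theta\nu)},\qquad\theta:=\xi\cdot\nu>0.
\]

\begin{define}
A \emph{ray} is a unit speed broken line $c:[0,L]\to\overline\Omega$ with endpoints in $\Omega$, which is
straight in $\Omega$ and meets $\Gamma$ finitely many times, each time transversally and with specular
reflection. Its length is $|c|=L$. Its \emph{gain} $G(c)$ is the product of the numbers $|R|$ over its
reflections. Given an open ball $\B\supset\Gamma$, the \emph{amplification rate} is
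\[
\omega=\inf\big\{a\in\R:\ \exists\,C,\ G(c)\leq Ce^{a|c|}\text{ for all rays }c\subset\B\big\}.
\]
The domain is \emph{non trapping} if the rays contained in $\B$ have bounded length.
\end{define}

These notions do not depend on $\B$, since a ray that leaves $\B$ never returns. On a non trapping domain
$\omega=-\infty$. We denote by $\bH^\sigma_T$ the restrictions to $t<T$ of the elements of $\bH^\sigma$ that
vanish for $t<0$. In particular
$\bH_T^{1/2}=H^{1/4}(0,T;L^2(\Gamma))\cap L^2(0,T;H^{1/2}(\Gamma))$. The meaning of $Bu$ for $u\in C_TL^2$ is
explained in paragraph \ref{secspaces}.

\begin{theo}\label{main}
The following assertions are equivalent.
\begin{enumerate}
\item[(i)] For some $T>0$ and every $g\in\bH^{1/2}_T$, the pure BVP has a unique solution in $C_TL^2$.
\item[(ii)] For every $T>0$ and $(u_0,f,g)\in L^2\times L^1_TL^2\times\bH^{1/2}_T$, the problem \eqref{IBVP}
has a unique solution in $C_TL^2$, and
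\begin{equation}\label{kreiss}
\|u\|_{C_TL^2}+\|u|_\Gamma\|_{\bH_T^{1/2}}+\|\partial_\nu u\|_{\bH_T^{-1/2}}
\lesssim\|u_0\|_{L^2}+\|f\|_{L^1_TL^2}+\|g\|_{\bH_T^{1/2}}.
\end{equation}
\item[(iii)] $B$ satisfies \eqref{UKL}, and $\omega<0$.
\end{enumerate}
When they hold, the solution of the pure BVP satisfies for every $s\geq0$
\begin{equation}\label{Hs}
\|u\|_{C_TH^s}+\|u\|_{L^2_TH^{s+1/2}(\Omega\cap\B)}+\|u|_\Gamma\|_{\bH_T^{s+1/2}}
+\|\partial_\nu u\|_{\bH_T^{s-1/2}}\lesssim\|g\|_{\bH_T^{s+1/2}}.
\end{equation}
\end{theo}

We call the problem \emph{well-posed} when these assertions hold. The exponent $1/2$ in (i) cannot be lowered
for any $B$ or $\Omega$, see remark \ref{rmqopt}. The next statement follows at once, using identity
\eqref{virial} for the last point.

\begin{coro}\label{cor1}
\begin{enumerate}
\item The Dirichlet problem is well-posed if and only if $\Omega$ is non trapping.
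\item Condition \eqref{UKL} is equivalent to well-posedness for all $B$ if and only if $\Omega$ is non
trapping.
\item If \eqref{UKL} holds and $|R|\leq e^{-a\theta}$ for some $a>0$, the problem is well-posed on every
domain.
\end{enumerate}
\end{coro}

When all rays are amplified, no amount of regularity of the data helps.

\begin{theo}\label{hadamard}
Assume that $\Omega$ is bounded, that \eqref{UKL} holds, and that $G(c)\gtrsim e^{\omega_1|c|}$ for all rays,
with $\omega_1>0$ (this is the case if $|R|\geq e^{a\theta}$ with $a>0$). Then there is no $T>0$ such that the
pure BVP has a unique solution in $C_TL^2$ for every $g\in\bigcap_\sigma\bH^\sigma_T$.
\end{theo}

As a first example, take $\partial_\nu u-\alpha(i\partial_t)^{1/2}u$ with $\alpha\in\C$. The quotient
$\kappa/z$ ranges over the closed fourth quadrant, and $|R|=|\alpha-i\theta|/|\alpha+i\theta|$. There are
three cases.
\begin{itemize}
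\item If $\im\alpha>0$, the problem is well-posed on every domain.
\item If $\im\alpha\leq0\leq\re\alpha$, it is well-posed on no domain.
\item If $\im\alpha\leq0$ and $\re\alpha<0$, it satisfies \eqref{UKL} and is well-posed exactly on non
trapping domains. For $\im\alpha<0$, theorem \ref{hadamard} applies on every bounded domain.
\end{itemize}
A differential example in dimension $2$ is $\partial_\nu u-i\alpha\partial_\ell u$, where $\partial_\ell$ is
the unit tangential derivative. It satisfies \eqref{UKL} when $\re\alpha\,\im\alpha>0$. Reversing a ray
inverts its gain, so this problem too is well-posed exactly on non trapping domains.

Our next result says that well-posedness implies scale invariant Strichartz estimates, even on a bounded
domain. By strictly convex we mean that all principal curvatures are positive.

\begin{theo}\label{strichartz}
Let $2<p<\infty$, $2\leq q<\infty$ and $s:=\frac d2-\frac dq-\frac2p\in[0,1]$. Assume one of the following:
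\begin{enumerate}
\item[(a)] $\frac3p+\frac2q\leq1$ if $d=2$, or $\frac1p+\frac1q\leq\frac12$ if $d\geq3$;
\item[(b)] $s=0$ and $\Omega$ is the exterior of finitely many disjoint strictly convex obstacles.
\end{enumerate}
If the problem is well-posed, the solution of the pure BVP satisfies
\[
\|u\|_{L^p_TL^q}\lesssim\|g\|_{\bH^{s+1/2}_T}.
\]
For the Dirichlet problem on a non trapping domain one can take $T=\infty$.
\end{theo}

A pair $(p,q)$ is called admissible if $2<p\leq\infty$ and $2/p+d/q=d/2$.

\begin{coro}\label{convex}
Let $\Omega$ be the exterior of one strictly convex obstacle and let $B$ satisfy \eqref{UKL}. For all
admissible pairs $(p,q)$, $(p_1,q_1)$, the solution of \eqref{IBVP} satisfies
\[
\|u\|_{L^p_TL^q}\lesssim\|u_0\|_{L^2}+\|f\|_{L_T^{p_1'}L^{q_1'}}+\|g\|_{\bH^{1/2}_T}.
\]
For the Dirichlet problem one can take $T=\infty$.
\end{coro}

The condition $\omega<0$ is a boundary counterpart of Mizohata's condition on first order terms
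\cite{Mizohata}. Rates of the same kind govern the \emph{large time} behaviour of wave equations: see
Bardos, Lebeau and Rauch \cite{BLR}, Lebeau \cite{Lebeau}, Galkowski \cite{Galk}, and above all Koch and
Tataru \cite{KT}, whose work on hyperbolic boundary problems is the closest to our resolvent estimate. An
interior analogue of that estimate, for an absorption index of variable sign, is due to Royer \cite{Royer}.
We prove it by the contradiction method of \cite{Lebeau,Burq02}. To deal with glancing rays, we use $B$ itself
to turn a solution into a solution of a Dirichlet problem. The necessity part uses beams in the spirit of
Ralston \cite{Ralston}. The borderline case $\omega=0$ requires an additional argument, in which the beam is
forced in phase at each reflection.

Let us also state what is not covered. The Neumann condition violates \eqref{UKL}, so it is not well-posed in
the above sense. On the half space, \cite{Au19} handles it and the exact transparent condition by means of
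symbols and of spaces $\mathcal H^s$ that are singular at glancing frequencies. We do not treat such symbols.
Nor do we discuss compatibility conditions for smooth nonzero $u_0$.

\paragraph{Plan of the article}
Section \ref{secback} collects notations and the known results that we use. In section \ref{seclin} we prove
that (iii) implies (ii) and \eqref{Hs}. Since (ii) trivially implies (i), theorem \ref{main} is completed by
the implication from (i) to (iii), which is proved in section \ref{secill} together with theorem
\ref{hadamard}. Section \ref{secstri} contains the Strichartz estimates, and section \ref{secNLS} the
nonlinear application.

\section{Notations and functional background}\label{secback}
\subsection{Notations}
The norm and scalar product of $L^2(\Omega)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, and
$\langle\cdot,\cdot\rangle_\Gamma$ is the duality on $\Gamma$. We write $L^p_TX=L^p(0,T;X)$,
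$C_TX=C([0,T];X)$, and $A=-\Delta$ with Dirichlet condition. A function on $\Omega$ is called smooth if it
belongs to every $H^k(\Omega)$. Balls are centered at the origin and contain $\Gamma$. Near $\Gamma$ we use
normal coordinates $(x',y)$ with $y=\operatorname{dist}(x,\Gamma)$, and we extend $\nu$ as $-\nabla y$. We fix
a cutoff $\chi_0(y)$, supported in a thin collar and equal to $1$ near $y=0$.

For $z\in Q$ we set
\[
h=1/|z|,\qquad\zeta=hz,\qquad\beta=\im z,\qquad\text{so that }\re\tau=2\beta\re z.
\]
The space $H^s_h$ is the Sobolev space in which each derivative is multiplied by $h$. On $\Gamma$ we put
$J=(1-h^2\Delta_\Gamma)^{1/2}$ and
\[
|\phi|_\sigma=\|J^\sigma\phi\|_{L^2(\Gamma)},\qquad|\Tr v|_s^2=|v|_{s+1/2}^2+|h\partial_\nu v|_{s-1/2}^2.
\]
For a function $v$ on $\Omega$, $Bv$ stands for $B_1(z)v|_\Gamma+B_2(z)\partial_\nu v$. The operators $B_1(z)$
and $h^{-1}B_2(z)$ are semiclassical pseudodifferential operators with symbols $b_1(x,\xi',\zeta)$ and
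$b_2(x,\xi',\zeta)$, uniformly in $\zeta$. In particular $|Bv|_{s+1/2}\lesssim|\Tr v|_s$. We use the
semiclassical calculus as presented in \cite{Zworski}, and $\Op$ is the Weyl quantization.

\subsection{Functional spaces}\label{secspaces}
For $\sigma\in\R$, the space $\bH^\sigma$ on $\R\times\Gamma$ has the norm
$\|(1+|D_t|-\Delta_\Gamma)^{\sigma/2}g\|_{L^2}$. The following facts are classical \cite{LM}.
\begin{enumerate}
\item The spaces $\bH^\sigma_T$ form an interpolation scale, in which the restrictions of
$C_c^\infty((0,\infty)\times\Gamma)$ are dense. For $\sigma>1$, $\bH^\sigma\subset C_tH^{\sigma-1}(\Gamma)$.
\item Multiplication by the indicator function of a time interval is bounded on $\bH^{\pm1/2}$, uniformly
with respect to the interval. The dual of $\bH_T^{1/2}$ is $\bH_T^{-1/2}$.
\item For fixed $\gamma>0$ and $g$ supported in $t\geq0$,
\begin{equation}\label{planch}
\|e^{-\gamma t}g\|^2_{\bH^\sigma}\sim\int_{\re\tau=\gamma}|z|^{2\sigma}|\mL g(\tau)|_\sigma^2\,|d\tau|.
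\end{equation}
\end{enumerate}
By \eqref{planch} and the Paley-Wiener theorem, $B$ is causal and maps $\bH^\sigma_T\times\bH_T^{\sigma-1}$
continuously to $\bH^\sigma_T$ for every $\sigma$.

Let $u\in C_TL^2$ satisfy the first two lines of \eqref{IBVP} with $f\in L^1_TL^2$. Then $U=\int_0^tu$ and
$\Delta U$ belong to $C_TL^2$, so $U$ has Cauchy data in $C_T(H^{-1/2}\times H^{-3/2})$. Their time
derivatives define $(u|_\Gamma,\partial_\nu u)\in\bH_T^{-5/2}\times\bH_T^{-7/2}$, which depend continuously on
$(u,f)$. This gives a meaning to $Bu=g$. Smooth solutions satisfy the mass identity
\begin{equation}\label{mass}
\frac d{dt}\|u\|^2=2\im\langle f,u\rangle-2\im\langle\partial_\nu u,u\rangle_\Gamma.
\end{equation}
With fact 2, it gives
\begin{equation}\label{mass2}
\|u\|_{C_TL^2}\lesssim\|u_0\|+\|f\|_{L^1_TL^2}+\|u|_\Gamma\|_{\bH_T^{1/2}}+\|\partial_\nu u\|_{\bH_T^{-1/2}}.
\end{equation}

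\subsection{The Helmholtz equation}\label{sechelm}
Let $z\in Q$, $v\in H^1(\Omega)$ and $F:=h(\Delta+z^2)v\in L^2$. Green's formula reads
\[
\|h\nabla v\|^2-\zeta^2\|v\|^2=h\langle h\partial_\nu v,v\rangle_\Gamma-h\langle F,v\rangle.
\]
Multiplying by $\bar\zeta$ and taking the imaginary part, we get
\begin{equation}\label{green}
\beta\|v\|^2_{H^1_h}\leq|v|_{1/2}\,|h\partial_\nu v|_{-1/2}+\|F\|\,\|v\|.
\end{equation}
For $s\geq0$, $h\leq1$ and balls $\B_1\Subset\B$, elliptic regularity for $1-h^2\Delta$ gives
\begin{equation}\label{ell}
\|v\|_{H_h^{s+1}(\Omega\cap\B_1)}\lesssim\|v\|_{L^2(\Omega\cap\B)}+h\|F\|_{H^s_h}+h^{1/2}|v|_{s+1/2}.
\end{equation}
The $L^2$ solutions of $(\Delta+z^2)v=0$ are the functions $P(z)\phi$, $\phi\in H^{-1/2}(\Gamma)$, where
$P(z)$ is the Poisson operator. The Dirichlet to Neumann map $N(z)=\partial_\nu P(z)$ and the operator
\[
M(z)=B_1(z)+B_2(z)N(z)
\]
are holomorphic in $z$. If $z=\lambda z_0$ with $z_0\in Q$ fixed and $\lambda\to\infty$, the Dirichlet problem
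is elliptic with parameter (see e.g.\ \cite{Grubb}). Then $\lambda^{-1}N(z)$ and $M(z)$ are semiclassical
pseudodifferential operators with small parameter $1/\lambda$, and their principal symbols are $\kappa$ and
$\mD$ evaluated at $z_0$. Under \eqref{UKL} it follows that, for each $\sigma$,
\begin{equation}\label{inv}
M(z)\text{ is invertible on }H^\sigma_h(\Gamma),\text{ with uniform bounds, for large real }\tau.
\end{equation}

\subsection{The billiard flow and semiclassical measures}\label{secflow}
Along a ray with position $x$ and direction $\xi$, the quantity $x\cdot\xi$ grows at unit speed between
reflections. At the $j$-th reflection it decreases by $\vartheta_j:=2\theta_j\,x_j\cdot\nu(x_j)$. Hence rays
contained in $\B$ satisfy
\begin{equation}\label{virial}
\sum_j\vartheta_j=|c|+O(1),\qquad|\vartheta_j|\lesssim\theta_j.
\end{equation}

Let $\Sigma=\overline\Omega\times S^{d-1}$, $X=\xi\cdot\nabla_x$, and
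$\Sigma_{\rm tr}=\{(x,\xi)\in\Sigma:\ x\in\Gamma,\ \xi\cdot\nu\neq0\}$. Let $\Sigma_b$ be the quotient of
$\Sigma$ in which each point of $\Sigma_{\rm tr}$ is identified with its reflection. Because contacts are of
finite order, the generalized billiard flow $\varphi_r$ of Melrose and Sj\"ostrand is a continuous flow on
$\Sigma_b$ (\cite{MS}, \cite[section 24.3]{Horm}). We run it at unit speed. Each trajectory meets
$\Sigma_{\rm tr}$ at most countably many times. For every $L$, the trajectory of almost every point is a ray
on $[0,L]$ \cite[chapter 6]{CFS}. In particular our definition of non trapping agrees with the usual one.

We denote by $\underline v$ the extension of $v$ by zero. If $h\to0$ along a sequence and $V,F$ are bounded in
$L^2_{\rm loc}(\overline\Omega)$, then along a subsequence there are Radon measures $\mu_V\geq0$ and
$\mu_{F,V}$ such that, for $a\in C_c^\infty(T^*\R^d)$,
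\[
\langle\Op(a)\underline V,\underline V\rangle\to\int a\,d\mu_V,\qquad
\langle\Op(a)\underline F,\underline V\rangle\to\int a\,d\mu_{F,V}.
\]
Here the kernels are cut off to have compact support. We need the propagation theorem for the
\emph{Dirichlet} problem only. It goes back to \cite{GL,Lebeau,BL}. The form below is \cite[lemma 4.8]{GSW},
written with our normalizations. It is a local statement, in which trapping plays no role.

\begin{theo}[\cite{GL,Lebeau,BL,GSW}]\label{propag}
Let $V\in H^2\cap H^1_0(\Omega)$ be supported in a fixed ball. Assume that $V$ and $F=h^{-1}(h^2\Delta+1)V$
are bounded in $L^2$ as $h\to0$. Then $\mu_V$ and $\mu_{F,V}$ are carried by $\Sigma$, and for every real
$Z\in C_c(\Sigma_b)$
\[
\int(Z\circ\varphi_t-Z)\,d\mu_V=-\int_0^t\int Z\circ\varphi_r\,d(\im\mu_{F,V})\,dr.
\]
\end{theo}

\section{Linear estimates}\label{seclin}
Condition \eqref{UKL} is assumed in this section. We first show that it controls the Cauchy data by $Bv$ and a
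local norm of $v$. We then remove the local norm when $\omega<0$, and finally return to the time variable.

\subsection{The Kreiss-Lopatinskii condition and the traces}
The next lemma is a version of the Kreiss-Sakamoto estimate. We include a proof, since the symmetrizer is
explicit here.

\begin{lemma}\label{trace}
Let $s\geq0$ and $\B_1\Subset\B$. For $z\in Q$ with $|z|$ large, $v\in H^{s+1}(\Omega)$ and
$F=h(\Delta+z^2)v\in H^s(\Omega)$,
\[
|\Tr v|_s+\|v\|_{H^{s+1}_h(\Omega\cap\B_1)}\lesssim|Bv|_{s+1/2}+\|v\|_{L^2(\Omega\cap\B)}+\|F\|_{H^s_h}.
\]
\end{lemma}

\begin{proof}
By density we may take $v$ smooth. The vector $V=(J^{s+1/2}\chi_0v,\ J^{s-1/2}h\partial_y(\chi_0v))$ satisfies
\[
h\partial_yV=\Op(\langle\xi'\rangle\mathcal A)V+h\mathcal F,\qquad
\mathcal A=\begin{pmatrix}0&1\\k^2&0\end{pmatrix},\qquad
k^2=\frac{|\xi'|_y^2-\zeta^2}{|\xi'|_0^2+|\zeta|^2}.
\]
Here $|\cdot|_y$ is the metric of the parallel hypersurface, $\langle\xi'\rangle^2=1+|\xi'|^2_0$, and
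\[
\|V\|+\|\mathcal F\|\lesssim\mathcal E:=\|v\|_{H^{s+1}_h(\Omega\cap\B_1)}+\|F\|_{H^s_h}.
\]
At $y=0$, the operator $V\mapsto J^{s+1/2}Bv$ has principal symbol $b=(b_1,-\langle\xi'\rangle b_2)$.

We construct a Hermitian form $S$ on $\C^2$, smooth and homogeneous of degree $0$ in
$(\xi',\zeta)$, $\zeta\in\overline Q$, such that
\[
S':=S\mathcal A+\mathcal A^*S\geq0\text{ for small }y,\qquad S>0\text{ on }\ker b\setminus\{0\}\text{ for }y=0.
\]
Note that $S'(V)$ is the derivative of $S(V)$ along $V'=\mathcal AV$. Both conditions are convex. By a
partition of unity, it suffices to work near one point of the compact set $\{|\xi'|_0^2+|\zeta|^2=1,\ y=0\}$.
Recall that $\im k^2\leq0$.

If $k^2\neq0$ at this point, the root $k$ with $\re k\geq0\geq\im k$ is smooth nearby. We take
$S=|V_2+kV_1|^2$, so that $S'=2\re k\,S\geq0$. If $S(V)=0$ then $bV=\mD V_1$, so \eqref{UKL} gives the second
condition.

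If $k^2=0$ at this point, write $k^2=a-i\gamma$ nearby, with $a$ real and $\gamma\geq0$. We take
\[
S=|V_2|^2-a|V_1|^2+\eps\im(V_1\overline{V_2})+\frac{2\gamma}\eps\re(V_1\overline{V_2}).
\]
A direct computation gives
\[
S'=\gamma\Big(2\im(V_1\overline{V_2})+\Big(\eps+\frac{2a}\eps\Big)|V_1|^2+\frac2\eps|V_2|^2\Big),
\]
which is nonnegative where $|a|\leq\eps^2/4$. At the point itself $a=\gamma=0$ and $b_1=\mD\neq0$. Thus
$|V_1|\lesssim|V_2|$ on $\ker b$, and $S$ is positive on $\ker b$ for small $\eps$. This persists nearby.

By compactness, $S+Cb^*b\geq1/C$ at $y=0$ for some $C$. We take the support of $\chi_0$ so small that
$S'\geq0$ on it, and integrate $\partial_y\re\langle\Op(S)V,V\rangle_\Gamma$ over $y>0$. The sharp G\aa rding
inequality for systems gives $\re\langle\Op(S)V,V\rangle_\Gamma|_{y=0}\lesssim\mathcal E^2$. G\aa rding's
inequality on $\Gamma$ then gives $|\Tr v|_s\lesssim|Bv|_{s+1/2}+\mathcal E$. We conclude with \eqref{ell},
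whose last term is absorbed for small $h$.
\end{proof}

By \eqref{green}, the term $\|v\|_{L^2(\Omega\cap\B)}$ can be absorbed when $\beta$ is large. This would be
enough for a wave equation. For the Schr\"odinger equation it is not, since $\beta\to0$ along each line
$\re\tau=\gamma$ as $\re z\to\infty$.

\subsection{Gains and weights}
We now express gains as integrals along the flow. This gives them a meaning on gliding trajectories. Using
normal coordinates, we extend $w$ to $\Sigma$ by
\[
w=\chi_0(y)\big(b_1(x',\xi',1)+i(\xi\cdot\nu)b_2(x',\xi',1)\big).
\]
A \emph{weight} is a smooth positive function $m=|w|^2+n$ on $\Sigma$, constant for large $|x|$, such that
$n\geq0$ and, near $\Gamma$, $n$ is supported in $\{\xi\cdot\nu\geq\theta_0\}$ for some $\theta_0>0$. We call
it \emph{exact} if $n=0$ near $\Gamma$. Given a weight, we set
\[
I_L(\rho)=\int_0^L(X\log m)(\varphi_r\rho)\,dr.
\]
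The bounded function $X\log m$ is well defined and continuous on $\Sigma_b$ outside $\Sigma_{\rm tr}$. By
dominated convergence, $I_L$ is continuous on $\Sigma_b$. If the trajectory of $\rho$ on $[0,L]$ is a ray $c$,
then
\begin{equation}\label{cocycle}
e^{I_L(\rho)}=\frac{m(\varphi_L\rho)}{m(\rho)}\,\Pi_m(c),\qquad
\Pi_m(c):=\prod_j\frac{m_j^{\rm in}}{m_j^{\rm out}}
=\prod_j\Big(|R_j|^2+\frac{n_j^{\rm in}}{|w_j^{\rm out}|^2}\Big),
\end{equation}
where in and out denote the values just before and just after the $j$-th reflection.

\begin{lemma}\label{weights}
\begin{enumerate}
\item All rays satisfy $G(c)\leq Ce^{C|c|}$. In particular $\omega<+\infty$.
\item If $\omega<0$ and $\B'$ is a ball, there are a weight and $L>0$ such that $I_L(\rho)\leq-1$ whenever
$\rho$ and $\varphi_L\rho$ lie over $\B'$.
\item Under the assumptions of theorem \ref{hadamard}, there is an exact weight such that
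$I_L\geq2\omega_1L-C$ for all $L>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{UKL}, there are $\theta_0>0$ and a collar in which $\chi_0=1$, and $w\neq0$ whenever
$\xi\cdot\nu\leq2\theta_0$. Let $\chi_1(y)\in[0,1]$ be supported in this collar and equal to $1$ near
$\Gamma$. Let $\psi\geq0$ be smooth, equal to $0$ on $(-\infty,\theta_0]$ and to $1$ on $[2\theta_0,\infty)$.
For $\eps>0$,
\[
m_\eps=|w|^2+\eps\chi_0\psi(\xi\cdot\nu)+1-\chi_1
\]
is a weight. Since $G^2\leq\Pi_{m_1}$, point 1 follows from \eqref{cocycle}.

For point 2, choose $\ell$ such that $G(c)^2\leq1/4$ for all rays in $\B'$ of length at least $\ell$. A
reflection with $\theta\geq\theta_0$ is followed by a free flight whose length is bounded below. Hence a ray
of length at most $3\ell$ has at most $K=K(\ell)$ such reflections. Expand the last product in
\eqref{cocycle}. Apart from $G(c)^2$ there are at most $2^K$ nonzero terms. Each is $O(\eps)$ times a product
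of at most $K+1$ squared gains of subrays, and these are bounded by point 1. We can therefore fix $\eps$ such
that $\Pi_{m_\eps}\leq1/2$ for rays in $\B'$ with length in $[\ell,3\ell]$. Cutting a long ray into such
pieces, we see that $\Pi_{m_\eps}(c)\to0$ uniformly as $|c|\to\infty$. By \eqref{cocycle}, point 2 holds for
large $L$ when the trajectory of $\rho$ is a ray. It extends to all $\rho$ by density and continuity.

In point 3, $R$ never vanishes, so $w\neq0$ over a collar. With $\chi_1$ supported there, $m=|w|^2+1-\chi_1$
is an exact weight and $\Pi_m=G^2$. We conclude again by \eqref{cocycle} and density.
\end{proof}

\subsection{The resolvent estimate}

\begin{prop}\label{measure}
Consider sequences $z\in Q$ and $v\in H^1(\Omega)$ such that $|z|\to\infty$, $\im z\to\beta_*\in[0,\infty)$,
and
\[
(\Delta+z^2)v=0,\qquad\|v\|_{L^2(\Omega\cap\B)}=1,\qquad|Bv|_{1/2}\to0.
\]
Then there is a Radon measure $\mu\geq0$ on $\Sigma$ with the following properties.
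\begin{enumerate}
\item[(a)] $\mu(\{x\in\overline\B\})>0$, and $x\cdot\xi>0$ at the points of $\supp\mu$ with
$x\notin\overline\B$.
\item[(b)] For every weight $m$, every $L>0$ and every nonnegative $\chi\in C_c(\R^d)$,
\begin{equation}\label{key}
\int\big(e^{I_L-2\beta_*L}\,\chi\circ\varphi_L-\chi\big)\,m\,d\mu\geq0,
\end{equation}
with equality if $m$ is exact.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\zeta^2=1+2i\beta_*h+o(h)$, and $|\Tr v|_0$ is bounded by lemma \ref{trace}.

\emph{Step 1: the measure.} Suppose $\Omega$ is unbounded, and let $\chi_2\in C_c^\infty(\B)$ equal $1$ near
the obstacle. By \eqref{ell}, $F_0=h(\Delta+z^2)((1-\chi_2)v)$ is bounded in $L^2$. It is supported in $\B$,
and
\[
(1-\chi_2)v=h(h^2\Delta+\zeta^2)^{-1}F_0=-i\int_0^\infty e^{it(\zeta^2+h^2\Delta)/h}F_0\,dt\qquad\text{in }\R^d.
\]
The free resolvent is $O(1/|z|)$ from $L^2_{\rm comp}$ to $L^2_{\rm loc}$. So, whether $\Omega$ is bounded or
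not, $v$ is bounded in $H^1_h$ on bounded sets. Let $\mu=\mu_v$ along a subsequence. Since $\underline v$ is
locally bounded in $H_h^{1/4}(\R^d)$, no mass escapes to $|\xi|=\infty$, and
$\mu(\{x\in\overline\B\})\geq1$.

If $x\notin\overline\B$, $\xi\neq0$ and $x\cdot\xi\leq0$, the half line $x-t\xi$, $t\geq0$, stays at distance
$\gtrsim1+t$ from $\B$. For $a$ supported near $(x,\xi)$, non stationary phase gives
$\|\Op(a)e^{ith\Delta}F_0\|\lesssim h(1+t)^{-2}$. Hence $(x,\xi)\notin\supp\mu$. This proves (a).

\emph{Step 2: test functions vanishing on $\Gamma$.} Let $a\in C_c^\infty$ be real and
$\phi=\Op(a)\underline v$. By Green's formula,
\[
\langle v,(h^2\Delta+\bar\zeta^2)\phi\rangle
=h\langle v,h\partial_\nu\phi\rangle_\Gamma-h\langle h\partial_\nu v,\phi\rangle_\Gamma.
\]
Since $|\Tr\phi|_0=O(h^{-1/2})$, the right hand side tends to $0$. Thus $\mu$ is carried by $\Sigma$. If $a$
vanishes over $\Gamma$, then near $\Gamma$ we have $\Op(a)=yA_1+hA_2$ with $A_1,A_2$ of order $-\infty$, so
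$|\Tr\phi|_0=O(h^{1/2})$. Taking imaginary parts and dividing by $h$, we obtain
\begin{equation}\label{interior}
\int(X-2\beta_*)a\,d\mu=0\qquad\text{if }a|_{x\in\Gamma}=0.
\end{equation}
We apply this to $y\chi_0(ky)a$ with $a$ arbitrary and let $k\to\infty$. This gives
$\int_{y=0}(\xi\cdot\nu)a\,d\mu=0$, that is
\begin{equation}\label{notr}
\mu(\Sigma_{\rm tr})=0.
\end{equation}

\emph{Step 3: reduction to a Dirichlet problem.} Let $\Psi=\psi_0(-h^2\Delta_\Gamma)$, where
$\psi_0\in C_c^\infty(\R)$ equals $1$ on an interval so large that $\psi_0(|\xi'|_0^2)=1$ on
$\Sigma\cap\supp\chi_0$. We extend the boundary operator to the collar by
\[
W=\chi_0(y)\Psi\big(B_1(z)-B_2(z)\partial_y\big).
\]
It has the form $T_0+T_1h\partial_y$, where $T_0,T_1$ are tangential operators of order $-\infty$. Its
principal symbol on $\Sigma$ is $w$. We have
$\underline{h\partial_yv}=h\partial_y\underline v-hv|_\Gamma\otimes\delta_{y=0}$, and for $a\in C_c^\infty$
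the operator $\Op(a)$ maps the last term to $O(h^{1/2})$ in $L^2$. So for any operator $W'$ of this form, with
principal symbol $w'$, the sequence $W'v$ is bounded in $L^2$ and
\begin{equation}\label{symb}
\Op(a)\underline{W'v}-\Op(aw')\underline v\to0\quad\text{in }L^2.
\end{equation}
The commutator $h^{-1}[h^2\Delta,W]$ is a polynomial of degree two in $h\partial_y$ with tangential
coefficients of order $-\infty$. When we apply it to $v$, we can eliminate $(h\partial_y)^2v$ by the equation.
Therefore
\[
h^{-1}(h^2\Delta+1)Wv=W'v+o(1)\quad\text{in }L^2,
\]
where $W'$ is of the above form and $w'=2i(X-\beta_*)w$ on $\Sigma$.

The trace of $Wv$ is $\Psi Bv$, which tends to $0$. Let $v'=P(h^{-1}+i)\Psi Bv$. Estimate \eqref{green} and
lemma \ref{trace} for the Dirichlet condition give $\|v'\|_{H^1_h}\to0$. Hence
$h^{-1}(h^2\Delta+1)(\chi_0v')\to0$ in $L^2$. Theorem \ref{propag} thus applies to $V=Wv-\chi_0v'$, and by
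\eqref{symb}
\begin{equation}\label{muV}
\mu_V=|w|^2\mu,\qquad\im\mu_{F,V}=\im(w'\bar w)\,\mu=\big((X-2\beta_*)|w|^2\big)\mu.
\end{equation}

\emph{Step 4: proof of (b).} Consider the nonnegative function
\[
Z=\int_0^Le^{I_r-2\beta_*r}\,\chi\circ\varphi_r\,dr\in C_c(\Sigma_b).
\]
It satisfies $Z\circ\varphi_t=e^{2\beta_*t-I_t}\int_t^{L+t}e^{I_r-2\beta_*r}\chi\circ\varphi_r\,dr$. So $Z$ is
uniformly Lipschitz along the flow. Outside $\Sigma_{\rm tr}$ it has a derivative $XZ$ along the flow, which
is continuous there, and
\begin{equation}\label{XZ}
(X-2\beta_*)(Zm)=\big(e^{I_L-2\beta_*L}\chi\circ\varphi_L-\chi\big)m.
\end{equation}
We divide the identity of theorem \ref{propag} by $t$ and let $t\to0$. By \eqref{notr}, \eqref{muV} and
dominated convergence,
\begin{equation}\label{partw}
\int(X-2\beta_*)(Z|w|^2)\,d\mu=0.
\end{equation}
It remains to treat $n$. Let $\varrho$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ on
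$[1,\infty)$. By mollification, \eqref{interior} applies to $\varrho(ky)Zn$. As $Xy=-\xi\cdot\nu$, this gives
\[
\int\varrho(ky)(X-2\beta_*)(Zn)\,d\mu=\int k\varrho'(ky)(\xi\cdot\nu)Zn\,d\mu.
\]
For large $k$ the right hand side is nonnegative, and it is zero if $m$ is exact. By \eqref{notr}, $n$
vanishes near $\mu$-almost every point over $\Gamma$. So the left hand side tends to
$\int(X-2\beta_*)(Zn)\,d\mu$. Adding \eqref{partw} and using \eqref{XZ}, we obtain (b).
\end{proof}

\begin{prop}\label{resolvent}
Assume \eqref{UKL} and $\omega<0$. Let $s\geq0$ and let $\B$ be a ball. There is $\lambda_0$ such that for
$z\in Q$, $|z|\geq\lambda_0$, the operator $M(z)$ is invertible on $H^{s+1/2}(\Gamma)$, and
$v=P(z)M(z)^{-1}\phi$ satisfies
\begin{equation}\label{res}
|\Tr v|_s+\|v\|_{H^{s+1}_h(\Omega\cap\B)}\lesssim|\phi|_{s+1/2}.
\end{equation}
\end{prop}

\begin{proof}
We first show that $\|v\|_{L^2(\Omega\cap\B)}\lesssim|Bv|_{1/2}$ for $H^1$ solutions of $(\Delta+z^2)v=0$ with
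$|z|$ large. Otherwise there are sequences with $|z|\to\infty$, $\|v\|_{L^2(\Omega\cap\B)}=1$ and
$|Bv|_{1/2}\to0$. Lemma \ref{trace} and \eqref{green} show that $\im z$ is bounded, so proposition
\ref{measure} applies to a subsequence.

Let $\chi$ be radial and nonincreasing, equal to $1$ on $\overline\B$ and supported in a ball $\B'$. By (a),
$\chi\circ\varphi_L\leq\chi$ on $\supp\mu$. With $m$ and $L$ from point 2 of lemma \ref{weights}, inequality
\eqref{key} gives $(e^{-1}-1)\int\chi m\,d\mu\geq0$. This contradicts (a).

Since $\B$ is arbitrary, lemma \ref{trace} now gives \eqref{res} for all solutions $v\in H^{s+1}$, with
$\phi=Bv$. In particular $M(z)$ is bounded from below on $H^{s+1/2}$ for all $z$ in the connected set
$Q\cap\{|z|\geq\lambda_0\}$. It is invertible at one point of this set by \eqref{inv}, hence at all of them by
the method of continuity.
\end{proof}

\subsection{The pure boundary value problem}\label{secpure}
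In the rest of this section we assume (iii).

\paragraph{Existence and estimate \eqref{Hs}}
Let $g\in C_c^\infty((0,\infty)\times\Gamma)$. For $\re\tau\geq\gamma:=\lambda_0^2$ we set
$\mL u=P(z)M(z)^{-1}\mL g$. This function is holomorphic and rapidly decreasing with values in $H^{s+1}$.
Since $s$ is arbitrary, it defines a smooth solution $u$ that vanishes for $t\leq0$. We multiply \eqref{res}
by $|z|^{s+1/2}$ and use \eqref{planch} and causality. This bounds the last three terms on the left of
\eqref{Hs}.

For the first term, let $s=2k$ with $k\in\N$. By \eqref{mass2}, $\partial_t^ju$ is bounded in $C_TL^2$ for
$j\leq k$. For $j<k$ its trace is bounded in $\bH_T^{2(k-j)+1/2}\subset C_TH^{2(k-j)-1/2}$, and
$\Delta\partial_t^ju=-i\partial_t^{j+1}u$. Elliptic regularity and a descending induction on $j$ bound
$\partial_t^ju$ in $C_TH^{2(k-j)}$. The other values of $s$ follow by interpolation, and general $g$ by
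density.

\paragraph{Uniqueness}
Let $u\in C_TL^2$ be a solution with zero data, extended by $0$ to $t<0$. We convolve it in time with a
mollifier supported in $t>0$, and so we may assume that $u$ and $\Delta u$ are $C^\infty$ in $t$ with values
in $L^2$. Let $T'<T$, and let $\varrho(t)$ be equal to $1$ for $t\leq T'$ and to $0$ near $[T,\infty)$. Both
$(i\partial_t+\Delta)(\varrho u)$ and $B(\varrho u)$ vanish for $t<T'$. Their Laplace transforms are therefore
$O(e^{-T'\tau})$ in $L^2(\Omega)$ and $H^{-1/2}(\Gamma)$ as $\tau\to+\infty$. By \eqref{inv},
$\|\mL(\varrho u)(\tau)\|\lesssim\tau^Ce^{-T'\tau}$. This implies that $u=0$ for $t<T'$.

\subsection{Initial data and forcing terms}
As in the hyperbolic theory (see \cite{Metivier} and its references), we use an auxiliary strictly dissipative
problem. Let $\Lambda=(\partial_t-\Delta_\Gamma)^{1/2}$, and consider
\[
i\partial_tu^0+\Delta u^0=f,\qquad u^0|_{t=0}=u_0,\qquad\partial_\nu u^0=i\Lambda u^0\text{ on }\Gamma,
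\]
with $u_0\in C_c^\infty(\Omega)$ and $f\in C_c^\infty((0,T)\times\Omega)$. For $\re\tau\geq1$ and $\eta\geq0$,
\begin{equation}\label{accretive}
\re(\tau+\eta)^{1/2}\sim|\tau+\eta|^{1/2}\sim(|\tau|+\eta)^{1/2}.
\end{equation}
The quadratic form of the Laplace transformed problem is
\[
\|\nabla v\|^2-i\tau\|v\|^2-i\langle(\tau-\Delta_\Gamma)^{1/2}v,v\rangle_\Gamma.
\]
Looking first at its imaginary part, we see that its modulus is $\gtrsim|\tau|^{-1}\|v\|^2_{H^1}$. Subtract
from $u^0$ a function in $C_c^\infty([0,\infty)\times\Omega)$ whose $k$-th time derivative at $0$ is
$(i\Delta)^ku_0$ for all $k$. The new forcing term is flat at $t=0$. The Lax-Milgram and Paley-Wiener theorems
then give a solution $u^0\in C^\infty([0,\infty);H^1)$.

We multiply \eqref{mass} by $e^{-2t}$, integrate over $t>0$ and use \eqref{accretive}. This gives
\[
\|u^0|_\Gamma\|^2_{\bH_T^{1/2}}+\|\partial_\nu u^0\|^2_{\bH_T^{-1/2}}
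\lesssim\|u_0\|^2+\|f\|_{L^1_TL^2}\|u^0\|_{C_TL^2}.
\]
Together with \eqref{mass2}, it shows that the left hand side of \eqref{kreiss} for $u^0$ is
$\lesssim\|u_0\|+\|f\|_{L^1_TL^2}$. The construction extends to all $(u_0,f)$ by density. Adding to $u^0$ the
solution of the pure BVP with data $g-Bu^0\in\bH^{1/2}_T$, we solve \eqref{IBVP} and obtain \eqref{kreiss}.
Thus (iii) implies (ii).

\section{Ill-posedness}\label{secill}
\subsection{From the evolution problem to the Helmholtz equation}
We fix $T>0$ and a smooth function $\varrho(t)$ equal to $0$ for $t\leq T/4$ and to $1$ for $t\geq T/2$.

\begin{lemma}\label{test}
Let $s\in\N$. Assume that smooth solutions of the pure BVP that vanish near $t=0$ satisfy
\begin{equation}\label{apriori}
\|u(T)\|\leq C_0\|Bu\|_{\bH_T^{s+1/2}}.
\end{equation}
Let $v_j$ be finitely many smooth solutions of $(\Delta+z_j^2)v_j=0$, with $|z_j|$ large and
$\re\tau_j\geq|z_j|^{1/2}$. Then
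\[
\Big\|\sum_jv_j\Big\|\leq C_0\Big\|\varrho\sum_je^{\tau_j(t-T)}B(z_j)v_j\Big\|_{\bH_T^{s+1/2}}
+\sum_jO(|z_j|^{-\infty})\|v_j\|_{H^{s+1}}.
\]
\end{lemma}

\begin{proof}
Consider one term and drop the index. Put $a=\varrho e^{\tau(t-T)}$ and $a_1=\varrho'e^{\tau(t-T)}$. The
function $a_1$ is supported in $[T/4,T/2]$, and all its derivatives are $O(|z|^{-\infty})$. Let $u_1$ solve
$(i\partial_t-A)u_1=-ia_1v$ with $u_1(0)=0$. By the equation and elliptic regularity, all time derivatives of
$u_1$ are $O(|z|^{-\infty})\|v\|_{H^s}$ in $C_TH^{s+2}$.

The function $u=av+u_1$ is a smooth solution that vanishes near $t=0$, and $u(T)=v+u_1(T)$. It remains to
compare $B(av)$ with $aB(z)v$. The Laplace transform of their difference at $\tau'=-iz'^2$ is
\[
\mL a_1(\tau')\,\frac{B(z')v-B(z)v}{\tau'-\tau}.
\]
It is holomorphic for $\re\tau'>1$. Using \eqref{planch} on $\re\tau'=2$, we see that the difference is
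$O(|z|^{-\infty})\|v\|_{H^{s+1}}$ in $\bH_T^{s+1/2}$. We now sum over $j$ and apply \eqref{apriori}.
\end{proof}

If (i) holds, the closed graph theorem gives \eqref{apriori} with $s=0$. In that case, by fact 2 of paragraph
\ref{secspaces}, the first term on the right in lemma \ref{test} is
$\lesssim\|1_{t<0}\sum_je^{\tau_jt}B(z_j)v_j\|_{\bH^{1/2}}$. For a single term, using
$|\delta|\leq|\tau|+|\tau-i\delta|$, we find
\begin{equation}\label{single}
\|1_{t<0}e^{\tau t}\phi\|^2_{\bH^{1/2}}
\sim\int_\R\frac{\|(1+|\delta|-\Delta_\Gamma)^{1/4}\phi\|^2_{L^2(\Gamma)}}{|\tau-i\delta|^2}\,d\delta
\lesssim\frac{|z|}{\re\tau}|\phi|_{1/2}^2.
\end{equation}

\subsection{Necessity of the Kreiss-Lopatinskii condition}
\begin{prop}\label{necKL}
Assertion (i) implies \eqref{UKL}.
\end{prop}

\begin{proof}
Fix $(x,\xi')\in T^*\Gamma$ and $z_1,\dots,z_K\in Q$, and let $\tau_j,\kappa_j,\mD_j$ be the corresponding
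values of $\tau,\kappa,\mD$. Let $\phi_\lambda$ be an $L^2$ normalized coherent state on $\Gamma$ at
$(x,\xi')$, with semiclassical parameter $1/\lambda$, and let $v_j=P(\lambda z_j)\phi_\lambda$. By paragraph
\ref{sechelm}, $\lambda^{-1}\partial_\nu v_j=\kappa_j\phi_\lambda+o(1)$ and $Bv_j=\mD_j\phi_\lambda+o(1)$ in
all semiclassical Sobolev norms. Green's formula gives
\[
\lambda^2(\kappa_j^2-\bar\kappa_k^2)\langle v_j,v_k\rangle=\lambda(\kappa_j-\bar\kappa_k+o(1)),
\]
so $\lambda\langle v_j,v_k\rangle\to1/(\kappa_j+\bar\kappa_k)$. We square the inequality of lemma \ref{test},
multiply it by $\lambda$ and let $\lambda\to\infty$. The result is
\begin{equation}\label{frozen}
\sum_{j,k}\frac1{\kappa_j+\bar\kappa_k}
\leq C\int_\R(|\delta|+|\xi'|^2)^{1/2}\Big|\sum_j\frac{\mD_j}{\tau_j-i\delta}\Big|^2d\delta,
\end{equation}
with $C$ independent of all the choices. Take $K=1$ and $(\xi',z)$ in a bounded set. Since
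$\re\tau=2\re\kappa\,|\im\kappa|$, we obtain
\begin{equation}\label{frozen1}
\frac{\re\tau}{2|\kappa|}\leq|\im\kappa|\lesssim|\mD|^2.
\end{equation}

Suppose that $\mD$ vanishes at $(x,\xi',z_0)$, with $z_0\in\overline Q$. If $z_0\neq0$, take
$z^2=z_0^2+i\eps$, so that $\re\tau\geq\eps$. If $\kappa(z_0)\neq0$ then $\mD=O(\eps)$. If $\kappa(z_0)=0$
then $|\kappa|=\eps^{1/2}$ and $\mD=O(\eps^{1/2})$. In both cases \eqref{frozen1} fails as $\eps\to0$.

If $z_0=0$, we normalize $|\xi'|=1$ and take $\tau_j=4^{-j}$ for $1\leq j\leq K$. Then $|\kappa_j-1|\leq1/4$
and $|\mD_j|\lesssim2^{-j}$. The left hand side of \eqref{frozen} is $\gtrsim K^2$. The right hand side is at
most a constant times
\[
\sum_{j,k}2^{-j-k}\int_\R\frac{(1+|\delta|)^{1/2}\,d\delta}{(4^{-j}+|\delta|)(4^{-k}+|\delta|)}
\lesssim\sum_{j,k}(1+|j-k|)2^{-|j-k|}\lesssim K.
\]
This is a contradiction for large $K$.
\end{proof}

\begin{rmq}\label{rmqopt}
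If (i) held with $\bH^\sigma_T$ for some $\sigma<1/2$, the same argument would give \eqref{frozen} with right
hand side $0$. So the exponent $1/2$ is optimal for every $B$ and every $\Omega$.
\end{rmq}

\subsection{Beams}
\begin{prop}\label{beams}
Assume \eqref{UKL} and $\omega\geq0$, and let $s\in\N$. There is $\eps_0>0$ with the following property. Let
$0\leq\eps\leq1$ with $\beta:=\omega+\eps>0$. Suppose that
\begin{equation}\label{hypK}
|\Tr v|_0\leq K|Bv|_{s+1/2}
\end{equation}
for all smooth solutions of $(\Delta+z^2)v=0$ with $z=\lambda+i\beta$ and $\lambda$ large. Then
$K\eps\geq\eps_0$.
\end{prop}

\begin{proof}
In this proof the constants $K_1,K_2,K_3$ may depend on $K$ and $\eps$. No constant depends on the ray.

Let $v$ be smooth and $F=h(\Delta+z^2)v$. The function $v^0=h^{-1}(z^2-A)^{-1}F$ satisfies
$\|v^0\|\leq\|F\|/\beta$ by \eqref{green}. Lemma \ref{trace} for the Dirichlet condition bounds $|\Tr v^0|_s$.
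Applying \eqref{hypK} to $v-v^0$, and \eqref{green} to $v$, we get
\begin{equation}\label{source}
|\Tr v|_0\leq K|Bv|_{s+1/2}+K_1\|F\|_{H^s_h},\qquad\|v\|\leq K_1(|\Tr v|_0+\|F\|).
\end{equation}

\emph{Step 1: construction of the beam.} Fix a ray $c:[0,L]\to\B$ and a real $\chi\in C_c^\infty(0,L)$. Let
$r_1<\dots<r_k$ be the reflection times, $x_j=c(r_j)$, and $\xi_0,\dots,\xi_k$ the successive directions. Near
the segment of direction $\xi_j$ we use Euclidean coordinates $(r,x^\perp)$, where $r$ is the parameter of $c$
and $x^\perp\in\xi_j^\perp$. We set
\[
v_j=\lambda^{(d-1)/4}\chi(r)e^{izr}\psi_j(r,\lambda^{1/2}x^\perp),\qquad
2i\partial_r\psi_j+\Delta^\perp\psi_j=0,
\]
where $\psi_j(r,\cdot)$ is a Schwartz function of $L^2$ norm $1$. We cut $v_j$ off to a thin tube around the
segment and restrict it to $\Omega$. The cutoff produces errors $O(\lambda^{-\infty})$. A direct computation
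gives, in every $H^\sigma_h$,
\[
h(\Delta+z^2)v_j=2i\lambda^{(d-1)/4}\chi'(r)e^{izr}\psi_j(r,\lambda^{1/2}x^\perp)+O(\lambda^{-1}).
\]

Near $x_j$ we parametrize $\Gamma$ by $x_j+Y+\frac12\mathrm{II}(Y)\nu+O(|Y|^3)$, with $Y\in T_{x_j}\Gamma$.
The vectors $\xi_{j-1}$ and $\xi_j$ have the same tangential part $\xi'$. For $l\in\{j-1,j\}$, the trace of
$v_l$ near $x_j$ is, up to $o(1)$ in every $H_h^\sigma(\Gamma)$,
\[
\chi(r_j)e^{izr_j}\lambda^{(d-1)/4}e^{i\lambda\xi'\cdot Y}\Theta_l(\lambda^{1/2}Y),\qquad
\Theta_l(Y)=e^{\frac i2(\xi_l\cdot\nu)\mathrm{II}(Y)}\psi_l(r_j,\pi_lY).
\]
Here $\pi_l:T_{x_j}\Gamma\to\xi_l^\perp$ is the orthogonal projection. Starting from any $\psi_0$, we define
$\psi_j$ inductively by $\Theta_j=\Theta_{j-1}$. Both projections have Jacobian $\theta_j$, so the
normalization is preserved. Let $\Phi_j$ be the common leading term of the two traces. Near $x_j$, up to
$o(1)$,
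\[
h\partial_\nu v_l=i(\xi_l\cdot\nu)\Phi_j,\qquad Bv_l=w(x_j,\xi_l)\Phi_j.
\]
With $\vartheta_j$ as in \eqref{virial}, we finally set
\[
v=\sum_{j=0}^k\alpha_jv_j,\qquad\alpha_0=1,\qquad\alpha_j=e^{\eps\vartheta_j}R(x_j,\xi_{j-1})\,\alpha_{j-1}.
\]
By \eqref{virial}, on the segment of direction $\xi_j$ we have
\[
|\alpha_je^{izr}|^2\sim E(r):=G(c|_{[0,r]})^2e^{-2\omega r}.
\]
The coefficient of $\Phi_j$ in $Bv$ is $\alpha_{j-1}w(x_j,\xi_{j-1})(1-e^{\eps\vartheta_j})$, which is
$O(\eps\theta_j|\alpha_{j-1}|)$. Its coefficients in $v|_\Gamma$ and $h\partial_\nu v$ are
$\alpha_{j-1}+\alpha_j$ and $i\theta_j(\alpha_{j-1}-\alpha_j)$. At least one of these has modulus
$\geq\theta_j|\alpha_{j-1}|$.

\emph{Step 2: averaging.} Two of the pieces above are asymptotically orthogonal as $\lambda\to\infty$, unless
they are carried by the same oriented segment or by the same point of $T^*\Gamma$. This happens only for
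periodic rays. Their scalar product is then $e^{i\lambda\ell}(C+o(1))$, where $\ell\neq0$ is a multiple of the
period. So all cross terms disappear in the quadratic mean
\[
[a]:=\lim_{\lambda_1\to\infty}\Big(\frac1{\lambda_1}\int_{\lambda_1}^{2\lambda_1}a(\lambda)^2\,d\lambda\Big)^{1/2}.
\]
Step 1 therefore gives
\[
\big[\|v\|\big]^2\sim\int\chi^2E,\qquad\big[\|F\|_{H^s_h}\big]^2\sim\int\chi'^2E,\qquad
\big[|Bv|_{s+1/2}\big]\leq\frac\eps{\eps_0}\big[|\Tr v|_0\big],
\]
where $\eps_0$ depends only on $\Omega$, $B$ and $s$. Suppose that $K\eps<\eps_0$. Then the term containing
$Bv$ in \eqref{source} is absorbed, and for all rays in $\B$
\begin{equation}\label{poincare}
\int_0^L\chi^2E\,dr\leq K_2\int_0^L\chi'^2E\,dr.
\end{equation}
By density this holds for all Lipschitz functions $\chi$ that vanish at $0$ and $L$.

\emph{Step 3: contradiction.} Let $\delta>0$ satisfy $4K_2\delta^2\leq1$, and let $L$ be large. We apply
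\eqref{poincare} to $\chi=\min(1,r,L-r)\,e^{\delta\min(r,L-r)}$. The term in which the derivative falls on the
exponential is absorbed. We obtain
\[
e^{\delta L}E_*\leq K_3\Big(\int_0^1E+\int_{L-1}^LE\Big),\qquad E_*:=\int_{L/2}^{L/2+1}E.
\]
By the definition of $\omega$, $E(r')\leq C_\delta e^{\delta(r'-r)/2}E(r)$ for $r\leq r'$. Hence $\int_0^1E$
is bounded, while $\int_{L-1}^LE$ and $E(L)$ are $O(e^{\delta L/4}E_*)$. It follows that
$E_*=O(e^{-\delta L})$, and then that $E(L)=O(e^{-3\delta L/4})$. Thus
$G(c)\leq Ce^{(\omega-3\delta/8)|c|}$ for all rays in $\B$, short rays being covered by lemma \ref{weights}.
This contradicts the definition of $\omega$.
\end{proof}

\subsection{Proof of theorems \ref{main} and \ref{hadamard}}
\paragraph{End of the proof of theorem \ref{main}}
Assume (i). Condition \eqref{UKL} holds by proposition \ref{necKL}. Fix $\beta>0$, and let $v$ be a smooth
solution of $(\Delta+z^2)v=0$ with $z=\lambda+i\beta$. We have $\re\tau=2\beta\lambda$. For large $\lambda$,
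lemma \ref{test}, \eqref{single} and \eqref{green} give
\[
\|v\|\leq C\beta^{-1/2}|Bv|_{1/2}+O(\lambda^{-\infty})|\Tr v|_0,
\]
with $C$ independent of $\beta$. By lemma \ref{trace}, \eqref{hypK} holds with $s=0$ and
$K=C'(1+\beta^{-1/2})$. If $\omega\geq0$, proposition \ref{beams} gives $C'(\eps+\eps^{1/2})\geq\eps_0$ for
all $\eps\in(0,1]$, which is absurd. Hence $\omega<0$.\qed

\paragraph{Proof of theorem \ref{hadamard}}
Suppose that such a $T$ exists. The closed graph theorem on the Fr\'echet space $\bigcap_\sigma\bH^\sigma_T$
gives \eqref{apriori} for some $s\in\N$. There are arbitrarily long rays, so $\omega\geq\omega_1$. Let
$\beta_1=\omega_1/2$, and let $\beta_2>\omega$ be large. For large $|z|$ we consider the inequality
\begin{equation}\label{lower}
|\Tr v|_s\leq K(z)|Bv|_{s+1/2}\qquad\text{for all }v\in H^{s+1}\text{ with }(\Delta+z^2)v=0.
\end{equation}
\begin{itemize}
\item For $\im z\geq\beta_2$ it holds with $K$ bounded, by lemma \ref{trace} and \eqref{green}.
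\item For $\beta_1\leq\im z\leq\beta_2$ it holds with $K\lesssim|z|^C$, by lemmas \ref{test} and \ref{trace}
and density.
\item For $\im z=\beta_1$ it holds with $K$ bounded. Otherwise, by lemma \ref{trace}, proposition
\ref{measure} applies with $\beta_*=\beta_1$. Take the exact weight of lemma \ref{weights} and $\chi=1$ on
$\overline\Omega$. Then $\int(e^{I_L-2\beta_1L}-1)m\,d\mu=0$. This is impossible, since the integrand is
positive for large $L$.
\end{itemize}
By \eqref{inv} and the method of continuity, $M(z)$ is invertible on $H^{s+1/2}$ for $\im z\geq\beta_1$ and
$|z|$ large. Let $z_0=\lambda+i\omega$, and let $\mathcal C(z)\phi$ be the Cauchy data of $P(z)M(z)^{-1}\phi$.
We apply the maximum principle to the holomorphic operator $e^{-(z-z_0)^2}\mathcal C(z)$ on the rectangle
\[
|\re z-\lambda|\leq\lambda/2,\qquad\beta_1\leq\im z\leq\beta_2.
\]
We use the norms associated with $h=1/\lambda$, which are uniformly equivalent there to those associated with
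$z$. The operator is bounded on the horizontal sides and tends to $0$ on the vertical sides. Hence
\eqref{lower} holds on $\im z=\omega$ with $K$ bounded. This contradicts proposition \ref{beams} with
$\eps=0$.\qed

\section{Strichartz estimates}\label{secstri}
\subsection{Estimates for the homogeneous Dirichlet problem}
We work on a manifold $\mathcal M$ with boundary $\Gamma$, in one of two settings.
\begin{itemize}
\item \emph{Local setting.} If $\Omega$ is bounded, $\mathcal M=\overline\Omega$. Otherwise $\mathcal M$ is a
large flat torus containing $\overline\B$, from which the obstacle is removed. The time interval $I$ has
length $1/\lambda$.
\item \emph{Global setting.} $\Omega$ is non trapping, $\mathcal M=\overline\Omega$ and $I=\R$.
\end{itemize}
In this paragraph and the next, $A$ is the Dirichlet Laplacian of $\mathcal M$. For dyadic $\lambda\geq2$ let
$\Pi=\psi(A/\lambda^2)$, with a fixed $\psi\in C_c^\infty(0,\infty)$. For $\lambda=1$ we allow
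$\psi\in C_c^\infty(\R)$. Under the assumptions of theorem \ref{strichartz},
\begin{equation}\label{known}
\|e^{-itA}\Pi\phi\|_{L^p(I;L^q)}\lesssim\lambda^s\|\phi\|,\qquad
\|\partial_\nu e^{-itA}\Pi\phi\|_{L^2(I\times\Gamma)}\lesssim\lambda^{1/2}\|\phi\|.
\end{equation}
The first estimate is due to Blair, Smith and Sogge in case (a), see \cite[theorems 2.1 and 1.1]{BSS} for the
local and the global setting. It is due to Ivanovici in case (b), see \cite[theorems 1.3 and 1.7]{Iva}. For
the second one, Rellich's identity with a compactly supported vector field equal to $\nu$ on $\Gamma$ gives
\[
\|\partial_\nu e^{-itA}\phi\|^2_{L^2(I\times\Gamma)}
\lesssim\|\phi\|\,\|\phi\|_{H^1}+\|e^{-itA}\phi\|^2_{L^2(I;H^1(\Omega\cap\B))}.
\]
In the local setting the last term is $\lesssim\lambda^{-1}\|\phi\|_{H^1}^2$. In the global setting it is
$\lesssim\|(1+A)^{1/4}\phi\|^2$, by the local smoothing estimate \cite[proposition 2.7]{BGT}, whose constant
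does not depend on the time interval.

\subsection{Proof of theorem \ref{strichartz}}
By density we take $g\in C_c^\infty((0,\infty)\times\Gamma)$.

\paragraph{Reduction to one time frequency}
In the local setting, let $\chi\in C_c^\infty(\B)$ equal $1$ near the obstacle, or on $\overline\Omega$ if
$\Omega$ is bounded. The function $(1-\chi)u$ solves the equation on $\R^d$ with a compactly supported forcing
term, which is bounded in $L^2_TH^{s-1/2}$ by \eqref{Hs}. As in \cite{ST}, its estimate follows from the free
Strichartz and smoothing estimates and the Christ-Kiselev lemma \cite{CK}. It remains to estimate
$U=e^{-\gamma t}\chi u$ on $\R\times\mathcal M$, with $\gamma$ as in paragraph \ref{secpure}. For the
Dirichlet problem in the global setting we take $\chi=1$ and $\gamma=0$.

Let $U=\sum U_\lambda$ be a Littlewood-Paley decomposition \emph{in time}, where the time frequency $\delta$
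of $U_\lambda$ satisfies $1+|\delta|\sim\lambda^2$. Put $c_\lambda=\|(e^{-\gamma t}g)_\lambda\|_{\bH^{s+1/2}}$.
Since $2\leq p,q<\infty$, the Littlewood-Paley inequality for $L^q$ valued functions gives
$\|U\|^2_{L^pL^q}\lesssim\sum\|U_\lambda\|^2_{L^pL^q}$. So it suffices to prove
$\|U_\lambda\|_{L^pL^q}\lesssim c_\lambda$.

Let $a=U_\lambda|_\Gamma$ and $F=(i\partial_t+\Delta)U_\lambda$. We claim that
\begin{equation}\label{data}
\|a\|_{\bH^{s+1/2}}+\lambda^{s+1/2}\|a\|_{L^2L^2}+\lambda^{s-1/2}\|F\|_{L^2L^2}\lesssim c_\lambda.
\end{equation}
In the global setting this is clear, because $a=g_\lambda$ and $F=0$. In the local setting,
$F=[\Delta,\chi](e^{-\gamma t}u)_\lambda-i\gamma U_\lambda$, and \eqref{data} follows from \eqref{res} and
Plancherel's theorem. The same argument gives $\lambda^{s+1/2}\|U_\lambda\|_{L^2L^2}\lesssim c_\lambda$ in
that setting.

We choose $\psi$ equal to $1$ on a large enough interval, so that $|\delta+\eta|\gtrsim\lambda^2+\eta$
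whenever $\delta$ is a time frequency of $U_\lambda$, $\eta\geq0$ and $\psi(\eta/\lambda^2)\neq1$.

\paragraph{Control of $\Pi U_\lambda$}
By Green's formula,
\[
(i\partial_t-A)\Pi U_\lambda=\Pi F+(\partial_\nu\Pi)^*a.
\]
We use Duhamel's formula, the first estimate of \eqref{known}, the dual of the second one, and the
Christ-Kiselev lemma, which applies because $p>2$. In the global setting $\|U_\lambda(t)\|\to0$ as
$t\to-\infty$, and we get $\|\Pi U_\lambda\|_{L^pL^q}\lesssim\lambda^{s+1/2}\|a\|_{L^2L^2}\lesssim c_\lambda$.
In the local setting we start from a time in $I$ at which $\|U_\lambda\|$ is minimal, and we get
\[
\|\Pi U_\lambda\|_{L^p(I;L^q)}\lesssim\lambda^s\big(\lambda^{1/2}\|U_\lambda\|_{L^2(I;L^2)}
+\lambda^{-1/2}\|F\|_{L^2(I;L^2)}+\lambda^{1/2}\|a\|_{L^2(I;L^2)}\big).
\]
Summing over a partition of $\R$ into such intervals gives again the bound $c_\lambda$.

\paragraph{Control of $(1-\Pi)U_\lambda$}
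Let $h=1/\lambda$. Let $E$ solve $(\lambda^2-\Delta)E=0$ on $\mathcal M$, with $E|_\Gamma=a$. Elliptic
regularity and \eqref{data} give $\|E\|_{L^2H_h^{s+1}}\lesssim\lambda^{-s-1}c_\lambda$. The function
$U_\lambda-E$ vanishes on $\Gamma$, and
\[
(i\partial_t-A)(U_\lambda-E)=F-(i\partial_t+\lambda^2)E=O(\lambda^{1-s}c_\lambda)\quad\text{in }L^2L^2.
\]
By the choice of $\psi$, it follows that $\|(1-\Pi)(U_\lambda-E)\|_{L^2H^2_h}\lesssim\lambda^{-s-1}c_\lambda$.
The same bound holds for $\Pi E$. Since $s\leq1$, we conclude that
\[
\|(1-\Pi)U_\lambda\|_{L^2H_h^{s+1}}\lesssim\lambda^{-s-1}c_\lambda.
\]
Bernstein's inequality from $L^2_t$ to $L^p_t$ costs a factor $\lambda^{1-2/p}$. The Sobolev embedding
$H^{s+2/p}\subset L^q$ costs a factor $\lambda^{s+2/p}$. Hence
$\|(1-\Pi)U_\lambda\|_{L^pL^q}\lesssim c_\lambda$.\qed

\subsection{Proof of corollary \ref{convex}}
The domain is non trapping, so both the problem for $B$ and the Dirichlet problem are well-posed. Take $u_0,f$
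smooth and compactly supported. Let $u^0$ be the solution with these data and zero Dirichlet condition. By
\cite[theorem 1.7]{Iva} and the Christ-Kiselev lemma,
\[
\|u^0\|_{L^p(\R^+;L^q)}\lesssim\mathcal N:=\|u_0\|+\|f\|_{L^{p_1'}L^{q_1'}}.
\]
We estimate its normal derivative by duality, as is done in \cite{Au19} on the half space. For
$g_1\in C_c^\infty((0,T)\times\Gamma)$, let $u_1$ solve the homogeneous equation with $u_1|_\Gamma=g_1$ and
$u_1(T)=0$. Theorems \ref{main} and \ref{strichartz} apply to $\overline{u_1}(T-t)$. By Green's formula,
\[
\Big|\int_0^T\langle\partial_\nu u^0,g_1\rangle_\Gamma\,dt\Big|
\leq\|u_0\|\,\|u_1(0)\|+\|f\|_{L_T^{p_1'}L^{q_1'}}\|u_1\|_{L^{p_1}_TL^{q_1}}
\lesssim\mathcal N\|g_1\|_{\bH_T^{1/2}}.
\]
Hence $\|Bu^0\|_{\bH^{1/2}_T}\lesssim\mathcal N$. We now apply the same two theorems to $u-u^0$, which solves
the pure BVP with data $g-Bu^0$. For general data the solution is defined by density.

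For the Dirichlet problem $Bu^0=0$. The only global estimate that remains to be proved is the $L^\infty L^2$
bound for the pure BVP. Time frequencies of $e^{-itA}\phi$ correspond to spectral values of $A$, so
\eqref{known} gives $\|\partial_\nu e^{-itA}\phi\|_{\bH^{-1/2}}\lesssim\|\phi\|$. Therefore, uniformly in $t$,
\[
|\langle u(t),e^{-itA}\phi\rangle|=\Big|\int_0^t\langle g,\partial_\nu e^{-irA}\phi\rangle_\Gamma\,dr\Big|
\lesssim\|g\|_{\bH^{1/2}}\|\phi\|.\tag*{\qed}
\]

\section{Local and global existence, asymptotic behaviour}\label{secNLS}
Corollary \ref{convex} has the same form as the estimates on $\R^d$, so the usual $L^2$ theory
\cite{Cazenave} carries over.

\begin{theo}
Let $\Omega$ be the exterior of a strictly convex obstacle, and let $B$ satisfy \eqref{UKL}. Let
$1<a\leq1+4/d$, and let $p$ be such that $(p,a+1)$ is admissible. For $(u_0,g)\in L^2\times\bH^{1/2}_\infty$,
there is $T>0$ such that
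\[
i\partial_tu+\Delta u=\pm|u|^{a-1}u,\qquad u|_{t=0}=u_0,\qquad Bu=g
\]
has a unique solution in $C_TL^2\cap L^p_TL^{a+1}$. For the Dirichlet condition, $a=1+4/d$ and small data, the
solution is global, and there is $u_+\in L^2$ such that $\|u(t)-e^{-itA}u_+\|\to0$ as $t\to\infty$.
\end{theo}

\begin{proof}
Let $u_{\rm lin}$ be the solution of \eqref{IBVP} with data $(u_0,0,g)$, and $\mathcal Kf$ the solution with
data $(0,f,0)$. The equation reads $u=u_{\rm lin}\pm\mathcal K(|u|^{a-1}u)$. Let $\mathcal X=L^p_TL^{a+1}$
with $T\leq1$. Corollary \ref{convex} on $[0,1]$, causality and H\"older's inequality give
\[
\|\mathcal K(|u|^{a-1}u-|v|^{a-1}v)\|_{\mathcal X\cap C_TL^2}
\lesssim T^{1-\frac{d(a-1)}4}(\|u\|_{\mathcal X}+\|v\|_{\mathcal X})^{a-1}\|u-v\|_{\mathcal X}.
\]
Since $\|u_{\rm lin}\|_{\mathcal X}\to0$ as $T\to0$, the contraction principle gives a solution. The same
estimate on successive short intervals gives uniqueness.

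For the Dirichlet condition and $a=1+4/d$ the constants do not depend on $T$, so small data give a global
solution with $|u|^{a-1}u\in L^{p'}(\R^+;L^{(a+1)'})$. If $f$ and $g$ are smooth and compactly supported, the
solution of \eqref{IBVP} is such that $e^{itA}u(t)$ is constant for large $t$. By density and the global
$L^\infty L^2$ estimate, $e^{itA}u(t)$ converges in $L^2$ for all $f\in L^{p'}L^{(a+1)'}$ and
$g\in\bH^{1/2}_\infty$. We apply this with $f=\pm|u|^{a-1}u$.
\end{proof}

\end{document}
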